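\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\nul}{\operatorname{nl}}
\newcommand{\one}{\mathbf 1}
\newcommand{\cP}{\mathcal P}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Bootstrapping for Planar Bipartite Matching in Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The maximum matching problem asks for a largest set of edges no two of which share an endpoint. For bipartite planar graphs with $n$ vertices, we solve it deterministically in $O(n)$ time. This bound is optimal, and it improves both the $O(n\log^3 n/(\log\log n)^2)$ bound of Gawrychowski and Karczmarz~\cite{gk18} and the $O(n\log n)$ bound of Karczmarz~\cite{kar24} for the special case of perfect matching.
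\end{abstract}

\section{Introduction}

A matching in a graph is a set of pairwise disjoint edges. It is maximum if no matching is larger, and perfect if it covers every vertex. We study simple bipartite planar graphs with $n$ vertices. Such a graph has $O(n)$ edges, so $O(n)$ is the best running time one can hope for. To our knowledge, this bound was not known even for deciding whether a perfect matching exists.

The earlier bounds come from several lines of work:
\begin{itemize}
\item Algorithms for larger graph classes apply directly. Hopcroft and Karp~\cite{hk73} take $O(n^{3/2})$ time on sparse bipartite graphs, and the flow algorithm of Chen et al.~\cite{ckl22} takes $n^{1+o(1)}$ time. For planar graphs that need not be bipartite, Mucha and Sankowski~\cite{ms06} gave a randomized $\widetilde O(n^{\omega/2})$-time algorithm.

\item For perfect matching, Miller and Naor~\cite{mn95} gave a reduction to shortest paths with negative lengths in the dual graph. The shortest-path algorithms of Fakcharoenphol and Rao~\cite{fr06} and of Mozes and Wulff-Nilsen~\cite{mw10} then give $O(n\log^3n)$ and $O(n\log^2n/\log\log n)$ time. Karczmarz~\cite{kar24} reached $O(n\log n)$ by scaling.

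\item For maximum matching, that reduction does not apply, because the set of covered vertices is not known in advance. Borradaile et al.~\cite{bkmnw11} solved planar maximum flow with multiple sources and sinks, and hence this problem, in $O(n\log^3n)$ time. Gawrychowski and Karczmarz~\cite{gk18} saved a factor of $(\log\log n)^2$.

\item Linear time was known in restricted settings. Thurston~\cite{thu90} used height functions to tile a simply connected region by dominoes in linear time. For regions with holes, Thiant~\cite{thi03} obtained $O(n\log n)$. Brandes and Wagner~\cite{bw00} and Eisenstat and Klein~\cite{ek13} solved unit-capacity planar flow with one source and one sink in linear time.
\end{itemize}

\begin{table}[htbp]
\centering
\footnotesize
\caption{Selected bounds for matching in bipartite planar graphs, up to constant factors. The R/D column says whether the algorithm is randomized or deterministic. Here $\omega$ is the exponent of matrix multiplication.}
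\begin{tabular}{|l|l|l|l|l|l|}
\hline
Year & Authors & References & Matching & R/D & Running time\\ \hline
1973 & Hopcroft-Karp & \cite{hk73} & maximum & D & $n^{3/2}$\\ \hline
2006 & Mucha-Sankowski & \cite{ms06} & maximum & R & $n^{\omega/2}\log^{O(1)}n$\\ \hline
2006 & Fakcharoenphol-Rao & \cite{fr06,mn95} & perfect & D & $n\log^3n$\\ \hline
2010 & Mozes, Wulff-Nilsen & \cite{mw10,mn95} & perfect & D & $n\log^2n/\log\log n$\\ \hline
2011 & Borradaile et al. & \cite{bkmnw11} & maximum & D & $n\log^3n$\\ \hline
2018 & Gawrychowski-Karczmarz & \cite{gk18} & maximum & D & $n\log^3n/(\log\log n)^2$\\ \hline
2022 & Chen et al. & \cite{ckl22} & maximum & R & $n^{1+o(1)}$\\ \hline
2024 & Karczmarz & \cite{kar24} & perfect & D & $n\log n$\\ \hline
2026 & This work & Theorem~\ref{thm:informal} & maximum & D & $n$\\ \hline
\end{tabular}
\end{table}

\subsection{Our Results}

Our main theorem removes all logarithmic factors.

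\begin{theorem}[Informal version of Theorem~\ref{thm:formal}]
\label{thm:informal}
A maximum matching in a bipartite planar graph with $n$ vertices can be computed deterministically in $O(n)$ time.
\end{theorem}

By the usual proof of K\H{o}nig's theorem, a minimum vertex cover and a maximum independent set follow in the same time. We also obtain linear time for planar maximum flow with multiple sources and sinks, provided that the capacities are integers with bounded sum at each vertex. We do not treat non-bipartite graphs or large capacities.

Our use of tiers loosely follows the bootstrapping method of Hu and Song~\cite{hs26} for directed shortest paths. They let a smaller copy of their solver do the local work of the larger copy. At the smallest scale they precompute an order of short walks, which stays valid whatever label a search inherits. This order has a loose analogue in our algorithm. A region with $k$ boundary edges is replaced by one permutation of those edges, which stays valid whatever the rest of the graph later decides. One procedure combines such permutations, and its runs at each scale supply the input for its runs at the next. It takes $\widetilde O(L^{3/2})$ time on $L$ edges, while a region with $N$ vertices typically presents only $O(\sqrt N)$ edges. This overhead is polynomial, so unlike~\cite{hs26} we need an unbounded number of tiers. Their costs form a convergent series. We use no lemma of~\cite{hs26}.

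Several ingredients are known. The boundary behavior of a bipartite graph in a disk is a positroid, and its encoding by a permutation is due to Postnikov~\cite{pos06}. We use the form in~\cite{kls13} and the description by intervals in~\cite{oh11,arw16}. Joining adjacent boundary edges is called amalgamation in~\cite{abc16}, and our update rule is close to Oh's rules for deletion and contraction~\cite{oh08}. Tiskin~\cite{tis15} uses permutations in a similar way to compose distance matrices of grids. The data structure of Section~\ref{sec:table} is known from programming contests~\cite{joi16}. We prove all that we need about these objects.

\section{Preliminaries}

This section fixes our conventions for plane graphs and matroids. It also states the separator theorem that we use.

\paragraph{Numbers and sets.}
For integers $p\le q+1$, let $[p,q]:=\{p,\ldots,q\}$, which is empty when $p=q+1$. Let $[k]:=[1,k]$. We write $X+e$ and $X-e$ for adding and removing one element, and $\one[\cdot]$ for the indicator of a condition. The notation $\widetilde O$ hides logarithmic factors.

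\paragraph{Plane graphs.}
Graphs may have parallel edges. They have no self-loops unless we say so. Each edge consists of two \emph{halves}, one at each endpoint, and $\delta(v)$ is the set of halves at $v$. The embedding gives $\delta(v)$ a clockwise cyclic order. An embedding can be found in linear time~\cite{ht74}.

Contracting an edge with halves $a,b$ turns the cyclic orders $(a,a_1,\ldots,a_s)$ and $(b,b_1,\ldots,b_t)$ into $(a_1,\ldots,a_s,b_1,\ldots,b_t)$. To contract a connected vertex set $Z$, we contract a spanning tree of it and delete the resulting self-loops. If the complement of $Z$ is also connected, then the edges leaving $Z$ form a cycle of the dual graph, and the order at the new vertex is the order along this cycle. In that case the order does not depend on the tree, or on whether we contract in stages. Edges and halves keep their identities under contraction.

\paragraph{Blocks.}
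A block is a maximal connected subgraph with no cut vertex of its own. The blocks of a connected graph partition its edges and form a tree together with the cut vertices. This tree can be computed in linear time~\cite{tar72}.

\paragraph{Matroids.}
We use only elementary facts~\cite{oxl11}. A matroid $M$ on $E$ has a submodular rank function $\rk$, and its nullity is $\nul(X):=|X|-\rk(X)$. A set $X$ \emph{spans} $Y$ if $\rk(X\cup Y)=\rk(X)$. A loop lies in no base, and a coloop lies in every base. For bases $B,B'$ and $a\in B\setminus B'$, the exchange axiom gives $e\in B'\setminus B$ such that $B-a+e$ is a base. The bases of the dual $M^*$ are the complements of the bases of $M$, and its nullity is
\begin{equation}
\nul^*(X)=\rk(E)-\rk(E\setminus X).
\label{eq:dual}
\end{equation}
The \emph{greedy base} for a linear order of $E$ consists of the elements not spanned by their predecessors. It meets each prefix $X$ in $\rk(X)$ elements.

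\paragraph{Separators.}
Goodrich~\cite{goo95} gave a deterministic $O(n)$-time algorithm that computes a \emph{separator tree} of a planar graph. This is a tree of vertex sets whose root is the whole vertex set. Each set $X$ is partitioned into a separator of $O(\sqrt{|X|})$ vertices and at most two children. Each child has at most $2|X|/3$ vertices, and no edge joins the two children. A leaf is its own separator.

\paragraph{Computational model.}
We use a random-access machine with words of $O(\log n)$ bits. All algorithms are deterministic.

\section{Proof of Theorem~\ref{thm:informal}}

Section~\ref{sec:selection} reduces matching and flow to a common problem. Section~\ref{sec:gluing} shows that this problem can be solved one edge at a time, in any order. Section~\ref{sec:positroid} identifies the structure that planarity preserves, and Section~\ref{sec:profile} encodes it in linear space. Section~\ref{sec:update} gives the update rules, and Section~\ref{sec:table} implements them. Section~\ref{sec:merge} merges a whole region. Section~\ref{sec:bootstrap} bootstraps the merge across scales and proves the formal version of Theorem~\ref{thm:informal}.

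\subsection{Selections}
\label{sec:selection}

An unmatched vertex can lie anywhere in a region. We move this defect from the vertices to the edges, so that every vertex obeys an exact constraint.

\begin{definition}[Selection problem]
Let $G$ be a connected plane graph with at least one edge. Each vertex has an integer quota $\alpha(v)\in[0,|\delta(v)|]$. A \emph{selection} is a set $S$ of halves with $|S\cap\delta(v)|=\alpha(v)$ for all $v$. An edge is \emph{bad} if $S$ contains both or neither of its halves. A selection is \emph{optimal} if it minimizes the number of bad edges.
\end{definition}

In the flow problem, each arc of a planar digraph has a nonnegative integer capacity and each vertex has an integer $b(v)$. A flow $\phi$ is \emph{feasible} if it obeys the capacities and every net outflow $\partial\phi(v)$ lies between $0$ and $b(v)$. Its value is the total net outflow of the vertices with $b(v)>0$. Large values of $|b(v)|$ model unlimited sources and sinks.

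\begin{lemma}[Reductions]
\label{lem:reduction}
The following problems reduce in linear time to finding optimal selections in graphs of bounded degree and total size $O(n)$.
\begin{itemize}
\item[(a)] Maximum matching in a bipartite planar graph.
\item[(b)] Maximum feasible flow, when the capacities at each vertex sum to $O(1)$.
\end{itemize}
\end{lemma}
\begin{proof}
In both parts we discard isolated vertices and treat each connected component separately.

{\bf Proof of Part (a).}
Replace each vertex $v$ of degree $d_v$ by a path $v_1,z_1,v_2,\ldots,z_{d_v-1},v_{d_v}$, and attach its $i$th edge in clockwise order to $v_i$. The new graph $G'$ is planar and bipartite and has degree at most three. Every matching of $G$ extends to $G'$ by $\sum_v(d_v-1)$ path edges.

Let $\nu$ be the maximum matching size in $G$. Take a maximum matching of $G'$, let $F$ be its original edges, and let $s_v$ count the edges of $F$ at $v$. The path of $v$ contains at most $d_v-\max\{s_v,1\}$ matching edges. Hence $|F|\ge\nu+\sum_v(\max\{s_v,1\}-1)$. At each vertex in turn, delete all but one of the remaining edges of $F$. This leaves a matching of $G$ of size at least $\nu$.

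It remains to match $G'$. Set $\alpha(v):=1$ on one side and $\alpha(v):=|\delta(v)|-1$ on the other. A vertex of the first side \emph{proposes} the edge of its selected half, and a vertex of the second side proposes the edge of its unselected half. An edge is bad exactly when just one endpoint proposes it. The edges proposed twice form a matching $F'$, and there are $|V(G')|-2|F'|$ bad edges. Every matching is contained in such an $F'$. An optimal selection therefore gives a maximum matching.

{\bf Proof of Part (b).}
Replace each arc by parallel unit arcs, and clamp $b(v)$ to $[-\deg^-(v),\deg^+(v)]$. This keeps the maximum value, which is attained by a $0/1$ flow. Let each half claim a value in $\{0,1\}$ for its arc. A tail half is selected when it claims $1$, and a head half is selected when it claims $0$. Set $\alpha(v):=b(v)+\deg^-(v)$. A selection is then a system of claims with net outflow $b(v)$ at every $v$, and an arc is bad when its two claims differ.

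Any $0/1$ function $\phi$ on the arcs becomes a selection after we change $|\partial\phi(v)-b(v)|$ claims at each $v$. This creates at most $\|\partial\phi-b\|_1$ bad arcs. Conversely, the tail claims of a selection form a function $\phi$ for which $\|\partial\phi-b\|_1$ is at most the number of bad arcs. An optimal selection thus gives a minimizer $\phi$ of this norm.

Decompose $\phi$ into cycles and into paths from vertices of positive net outflow to vertices of negative net outflow. While $\partial\phi(v)>\max\{b(v),0\}$, delete a path starting at $v$. While $\partial\phi(v)<\min\{b(v),0\}$, delete a path ending at $v$. Each deletion lowers the norm by one at $v$ and raises it by at most one elsewhere. We obtain a feasible minimizer in linear time. A feasible flow of value $\lambda$ has norm $\|b\|_1-2\lambda$, so this flow is maximum.
\end{proof}

\subsection{Gluing one edge at a time}
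\label{sec:gluing}

The selections are the bases of a matroid $M_0$, the direct sum of the uniform matroids of rank $\alpha(v)$ on the sets $\delta(v)$. We eliminate an edge by requiring that it not be bad, whenever this is still possible.

\begin{definition}[Gluing]
Let $M$ be a matroid on $E$, and let $Y\subseteq E$ have two elements. The pair $Y$ is \emph{degenerate} if no base meets it in exactly one element. A base $B$ is \emph{admissible} if $Y$ is degenerate or $|B\cap Y|=1$. Define $M\circ Y$ on $E\setminus Y$ by taking as its bases the sets $B\setminus Y$ with $B$ admissible.
\end{definition}

We first check that the result is again a matroid. Its nullity differs from the old one in a simple way.

\begin{lemma}[The glued matroid]
\label{lem:glue}
The family $M\circ Y$ is a matroid, and the following hold.
\begin{itemize}
\item[(a)] The pair $Y$ is degenerate exactly when it consists of two loops or of two coloops.
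\item[(b)] If $Y$ is not degenerate, the nullity of $X$ in $M\circ Y$ is $\nul(X)+\one[X\text{ spans }Y]$.
\item[(c)] We have $(M\circ Y)^*=M^*\circ Y$ and $(M\oplus M')\circ Y=(M\circ Y)\oplus M'$.
\end{itemize}
\end{lemma}
\begin{proof}
{\bf Proof of Part (a).}
If one base contains $Y$ and another avoids $Y$, one exchange gives a base that meets $Y$ once. So a degenerate pair lies in every base or avoids every base. The converse is immediate. In this case $M\circ Y$ is the restriction of $M$ to $E\setminus Y$.

{\bf Proof of Part (b).}
Let $\mathcal I$ consist of the sets $I\subseteq E\setminus Y$ such that $I+y$ is independent for some $y\in Y$. This family is nonempty and closed under subsets. Fix $X\subseteq E\setminus Y$. If $X$ does not span $Y$, then every independent subset of $X$ is in $\mathcal I$. If $X$ spans $Y$, then every independent set $I+y$ with $I\subseteq X$ extends by elements of $X$ to size $\rk(X)$ and no further.

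All maximal members of $\mathcal I$ inside $X$ therefore have size $\rk(X)-\one[X\text{ spans }Y]$. So $\mathcal I$ is a matroid with this rank function. Its members have size at most $\rk(E)-1$, and those of that size are exactly the sets $B\setminus Y$ with $B$ admissible. Such a set exists, so $\mathcal I$ is the family of independent sets of $M\circ Y$.

{\bf Proof of Part (c).}
Complementing a base preserves the condition $|B\cap Y|=1$. So does adding a base of another summand.
\end{proof}

Gluing commits to an edge before the other edges have been examined. The exchange axiom shows that this commitment costs nothing.

\begin{lemma}[Any gluing order is optimal]
\label{lem:greedy}
Let $Y_1,\ldots,Y_m$ be the edges of $G$ in any order, each viewed as a pair of halves. Let $M_i:=M_{i-1}\circ Y_i$ and $B_m:=\varnothing$. For $i=m,\ldots,1$, let $B_{i-1}$ be a base of $M_{i-1}$ that is admissible for $Y_i$ and satisfies $B_{i-1}\setminus Y_i=B_i$. Then $B_0$ is an optimal selection.
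\end{lemma}
\begin{proof}
Let the cost of a base of $M_i$ be the number of pairs $Y_{i+1},\ldots,Y_m$ that it does not meet exactly once. We claim that some minimum-cost base of $M_{i-1}$ is admissible for $Y_i$.

Take a minimum-cost base $B$ that is not admissible. Then some base $B'$ meets $Y_i$ once. If $Y_i\subseteq B$, exchange the element of $Y_i\setminus B'$ for an element of $B'\setminus B$. This repairs $Y_i$ and spoils at most one other pair. If $B$ avoids $Y_i$, apply the same argument to the complementary bases. The claim follows.

An admissible base $B$ costs $\one[Y_i\text{ is degenerate}]$ more than $B\setminus Y_i$. Hence $B_{i-1}$ has minimum cost whenever $B_i$ does, and the lemma follows by induction.
\end{proof}

\subsection{Positroids and height functions}
\label{sec:positroid}

In a plane graph, the unglued halves of a region come in a cyclic order. The constraints on them turn out to involve only intervals of this order.

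From here through Section~\ref{sec:update}, $M$ is a matroid of rank $r$ on an ordered set, which we identify with $[k]$. Any integer names the element congruent to it modulo $k$. We write $\rho[p,q]$ for the rank of the set of elements named by $[p,q]$. To \emph{rotate} is to move the first element to the end.

\begin{definition}[Positroids and height functions]
The matroid $M$ is a \emph{positroid} if its bases are exactly the sets $B\subseteq[k]$ that satisfy some list of integer upper and lower bounds on quantities $|B\cap[p,q]|$ with $1\le p\le q\le k$. A \emph{height function} of a base $B$ is a map $h:\Z\to\Z$ with $h(j)-h(j-1)=\one[j\text{ names an element of }B]$.
\end{definition}

A bound on an interval is a difference constraint on heights, that is, an inequality $h(j)-h(i)\le c$. This gives the closure properties that we need.

\begin{lemma}[Closure properties]
\label{lem:closure}
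Uniform matroids are positroids. For a positroid $M$, the following hold.
\begin{itemize}
\item[(a)] Its dual and its rotation are positroids. So is its direct sum with another positroid whose elements are inserted consecutively at any place in the order.
\item[(b)] If $k\ge2$, then $M\circ\{1,k\}$ is a positroid.
\item[(c)] The pointwise minimum of two height functions of bases is a height function of a base.
\end{itemize}
\end{lemma}
\begin{proof}
A uniform matroid is defined by the condition $|B|=r$. We may add this condition to any list.

{\bf Proof of Part (a).}
Complementing $B$ turns interval bounds into interval bounds. For rotation, replace each bound on a proper prefix by the equivalent bound on its complement. For insertion, every base has the same number of inserted elements. Shift the bounds of the intervals that straddle the insertion point by this number.

{\bf Proof of Part (b).}
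Write the list as difference constraints on $h(0),\ldots,h(k)$, including $0\le h(j)-h(j-1)\le1$. If the pair is not degenerate, add $h(k-1)-h(1)=r-1$. The integer solutions describe the admissible bases.

An integer value for one variable exists exactly when each of its lower bounds is at most each of its upper bounds. These conditions are again difference constraints. Eliminating $h(0)$ and $h(k)$ in this way leaves interval bounds on $B\cap[2,k-1]$.

{\bf Proof of Part (c).}
The height functions of bases are the integer solutions of the listed constraints together with $0\le h(j)-h(j-1)\le1$ and $h(j+k)-h(j)=r$ for all $j$. The solutions of a system of difference constraints are closed under pointwise minimum.
\end{proof}

Lemma~\ref{lem:glue}-(b) asks whether an interval spans the glued pair. In a positroid, interval ranks answer this question. They also tell us how to undo the gluing.

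\begin{lemma}[Spanning and extension tests]
\label{lem:tests}
Let $M$ be a positroid in which $Y:=\{1,k\}$ is a pair that is not degenerate.
\begin{itemize}
\item[(a)] For $2\le p\le q+1\le k$, the interval $[p,q]$ spans $Y$ exactly when
\[
\kappa(p,q):=\rho[0,q]+\rho[p,k+1]-r-\rho[p,q]
\]
is zero.
\item[(b)] Let $B$ be a base of $M\circ Y$. If $|(B\cup\{1\})\cap[1,q]|\le\rho[1,q]$ for every $q\in[k]$, then $B\cup\{1\}$ is a base of $M$. Otherwise $B\cup\{k\}$ is a base of $M$.
\end{itemize}
\end{lemma}
\begin{proof}
{\bf Proof of Part (a).}
Let $X:=[p,q]$. The sets named by $[0,q]$ and $[p,k+1]$ cover $[k]$, and both contain $X\cup Y$. Submodularity gives $\kappa(p,q)\ge\rk(X\cup Y)-\rk(X)\ge0$. So $X$ spans $Y$ if $\kappa(p,q)=0$.

Now suppose $\kappa(p,q)\ge1$. Let $g$ be the height function of the greedy base for the order starting at $p$, with $g(p-1)=0$. Let $g'$ be the one for the order starting at $0$, with $g'(-1)=0$. Then
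\[
g(q)=\rho[p,q],\qquad g(1)=\rho[p,k+1]-r,\qquad g'(q)=\rho[0,q],\qquad g'(1)=\rk(Y).
\]
Set $t:=\rho[p,q]-\rho[0,q]$ and $h:=\min\{g,g'+t\}$. By Lemma~\ref{lem:closure}-(c), $h$ is a height function of a base $B$. We have
\begin{align*}
|B\cap(X\cup Y)|
&=h(q)-h(p-1)+h(1)-h(-1)\\
&\ge\rho[p,q]+h(1)-t\\
&=\rho[p,q]+\min\{\kappa(p,q),\rk(Y)\}>\rk(X).
\end{align*}
The first step uses that $[0,1]$ names $Y$. The second step uses $h(q)=\rho[p,q]$, $h(p-1)\le0$, and $h(-1)\le t$. The third step substitutes $g(1)$ and $g'(1)$. The last step holds because a pair that is not degenerate has positive rank. Hence $X$ does not span $Y$.

{\bf Proof of Part (b).}
At least one of the two sets is a base. If an inequality fails, then $B\cup\{1\}$ is dependent, so the other set is a base.

Suppose all the inequalities hold and $B\cup\{k\}$ is a base. Let $h$ be its height function, and let $g$ be that of the greedy base, with $h(0)=g(0)=0$. The inequalities say that $h+1\le g$ on $[1,k-1]$. Thus $\min\{h+1,g\}$ equals $h+1$ on $[1,k-1]$ and equals $h$ at $0$ and $k$. Its increments describe $B\cup\{1\}$, which is a base by Lemma~\ref{lem:closure}-(c).
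\end{proof}

\subsection{Precomputed boundary permutations}
\label{sec:profile}

There are $\Theta(k^2)$ interval ranks, which is more than we can afford to write down. One permutation determines all of them.

\begin{definition}[Profile]
For $i\in\Z$, let $f(i)$ be the least $j\ge i$ with $\rho[i,j]=\rho[i+1,j]$. Then $i\le f(i)\le i+k$ and $f(i+k)=f(i)+k$. The \emph{links} of $M$ are the pairs in
\[
A(M):=\{(i,f(i)):1\le i\le f(i)\le k\}.
\]
A pair $(i,j)$ with $i\le j$ is \emph{inside} $[p,q]$ if $p\le i$ and $j\le q$. The \emph{profile} of $M$ is $(A(M),A(M^*))$. Both sets are empty when $k=0$.
\end{definition}

The uniform matroid of rank $\alpha$ has $f(i)=i+\alpha$. In general, the profile is the map $f$ split into two parts, according to whether a value wraps around the end of the order.

\begin{lemma}[Properties of profiles]
\label{lem:profile}
The following hold for every ordered matroid.
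\begin{itemize}
\item[(a)] The map $f$ is a bijection, and $\rho[p,q]=|\{i\in[p,q]:f(i)>q\}|$. The greedy base consists of the elements that are not right ends of links in $A(M)$.
\item[(b)] The set $A(M)$ is the only set of pairs $i\le j$ in $[k]$ that has exactly $\nul([p,q])$ members inside each interval $[p,q]\subseteq[k]$.
\item[(c)] We have $A(M^*)=\{(f(i)-k,i):i\in[k],\ f(i)>k\}$.
\item[(d)] The profile of a direct sum is the union of the profiles of its summands, each taken in its induced order.
\end{itemize}
\end{lemma}
\begin{proof}
{\bf Proof of Part (a).}
For $i\le q$ we have $\rho[i,q]-\rho[i+1,q]=\one[f(i)>q]$, because an element spanned by a set is spanned by its supersets. Summing over $i$ gives the formula. Comparing the formula for $q$ and $q-1$ gives
\[
\rho[p,q]-\rho[p,q-1]=1-|\{i\in[p,q]:f(i)=q\}|.
\]
The left side is nonnegative for every $p\le q$, so $f$ is injective. By periodicity it permutes the residues modulo $k$, and hence it is a bijection. The case $p=1$ describes the greedy base.

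{\bf Proof of Part (b).}
The count restates the formula in Part (a). By induction on $q-p$, the counts determine whether $(p,q)$ is a member.

{\bf Proof of Part (c).}
For $[p,q]\subseteq[k]$, we have
\[
\nul^*([p,q])=\rho[p,p+k-1]-\rho[q+1,p+k-1]=|\{i\in[p,q]:f(i)-k\ge p\}|.
\]
The first step is Eq.~\eqref{eq:dual}, and the second step follows from Part (a). The right side counts the stated pairs inside $[p,q]$. Now apply Part (b) to $M^*$.

{\bf Proof of Part (d).}
Nullity is additive over direct summands, and duality commutes with direct sums. Apply Part (b).
\end{proof}

By Part (c), the profile and the values $f(1),\ldots,f(k)$ determine each other in $O(k)$ time. We can therefore move the starting point of the order anywhere in $O(k)$ time.

\subsection{Updating a profile}
\label{sec:update}

We store a set of links in a table indexed by left ends. Apart from a constant number of cells, gluing acts on this table like one pass of bubble sort.

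\begin{definition}[Tables and scans]
A \emph{table} is an array in which each cell is blank or holds an integer. A \emph{scan with carry $c$} visits the nonblank cells from left to right. Whenever a cell holds a value larger than the carry, the two are swapped. The scan returns its final carry.
\end{definition}

We state the rules for $A(M)$. By Lemmas~\ref{lem:glue}-(c) and~\ref{lem:closure}-(a), exchanging the roles of $M$ and $M^*$ gives the rules for $A(M^*)$. Both updates read the old profile.

\begin{lemma}[Update rules]
\label{lem:update}
Let $M$ be a positroid. In Parts (b) and (c), let $k\ge2$ and $Y:=\{1,k\}$.
\begin{itemize}
\item[(a)] To rotate, rename $1$ as $k+1$. A link $(1,1)\in A(M)$ becomes $(k+1,k+1)$. Any other link of $A(M)$ with left end $1$ is removed. If $(1,y)\in A(M^*)$ with $y>1$, then $(y,k+1)$ is added.
\item[(b)] The pair $Y$ is degenerate exactly when $(1,1)$ and $(k,k)$ both lie in $A(M)$ or both lie in $A(M^*)$. In that case gluing only removes these two links.
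\item[(c)] Otherwise, form a table on $[2,k-1]$ whose cell $i$ holds $f(i)$ if $f(i)\le k+1$ and is blank if not. Scan it with carry $\max\{f(0),f(1)\}$, and then erase the values $k$ and $k+1$. The resulting table stores $A(M\circ Y)$.
\end{itemize}
\end{lemma}
\begin{proof}
{\bf Proof of Part (a).}
The new links are the pairs $(i,f(i))$ inside $[2,k+1]$. The only possible addition is $(y,k+1)$ with $y:=f^{-1}(k+1)\ge2$. We have $y=k+1$ exactly when $f(1)=1$. Otherwise $(1,y)\in A(M^*)$ by Lemma~\ref{lem:profile}-(c).

{\bf Proof of Part (b).}
An element $i$ is a loop exactly when $(i,i)\in A(M)$, and a coloop exactly when $(i,i)\in A(M^*)$. Such an element is a direct summand. Apply Lemmas~\ref{lem:glue}-(a) and~\ref{lem:profile}-(d).

{\bf Proof of Part (c).}
For $2\le p\le k$, let $c_p$ be the carry after the cells before $p$. Since $f(0)$ and $f(1)$ are at most $k+1$,
\[
c_p=\max\{f(i):0\le i<p,\ f(i)\le k+1\}.
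\]
For $2\le p\le q+1\le k$, we have
\begin{align*}
\kappa(p,q)&=(\rho[0,q]-\rho[p,q])-(\rho[0,k+1]-\rho[p,k+1])\\
&=|\{i\in[0,p-1]:q<f(i)\le k+1\}|.
\end{align*}
The first step uses $r=\rho[0,k+1]$, and the second step follows from Lemma~\ref{lem:profile}-(a). By Lemma~\ref{lem:tests}-(a),
\begin{equation}
[p,q]\text{ spans }Y\quad\Longleftrightarrow\quad c_p\le q.
\label{eq:carry}
\end{equation}
The empty set does not span $Y$, so $c_{q+1}>q$ for every $q\in[1,k-1]$. In particular, a nonblank cell $i$ ends with the value $\min\{f(i),c_i\}\ge i$.

Fix a nonempty interval $[p,q]\subseteq[2,k-1]$. Before the scan, exactly $\nul([p,q])$ of its cells hold a value at most $q$. The scan adds $c_p$ to the multiset of values in these cells and removes $c_{q+1}>q$. Afterwards the table therefore has $\nul([p,q])+\one[c_p\le q]$ pairs inside $[p,q]$. By Eq.~\eqref{eq:carry} and Lemma~\ref{lem:glue}-(b), this is the nullity of $[p,q]$ in $M\circ Y$. Erasing $k$ and $k+1$ changes none of these counts. Lemma~\ref{lem:profile}-(b) completes the proof.
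\end{proof}

For example, let $M$ be the direct sum of uniform matroids of rank $2$ on $\{1,2,3\}$ and of rank $1$ on $\{4,5,6\}$. Then $f(0)=4$ and $f(1)=3$, and cells $2,4,5$ hold $7,5,6$. The rule gives the links $(2,4)$ and $(4,5)$. These are the links of the glued matroid, whose bases are all pairs from $\{2,3,4,5\}$ except $\{4,5\}$.

\subsection{Lazy scans}
\label{sec:table}

One scan may change every cell. Its effect on the multiset of values in a group of consecutive cells is small, so we postpone the work on individual cells.

\begin{lemma}[Table operations]
\label{lem:table}
Consider a table with $N\ge2$ cells. Any $O(N)$ operations of the following kinds can be performed online in $O(N^{3/2}\log N)$ total time: reading a cell, writing or erasing a cell, finding a cell of maximum value, and scanning.
\end{lemma}
\begin{proof}
Cut the table into $O(\sqrt N)$ groups of $O(\sqrt N)$ consecutive cells. Each group stores an old copy of its cells, the carries that have entered it since that copy was made, and a max-heap of its current values.

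When a scan enters a group with carry $c$, record $c$ and insert it into the heap. Then extract the maximum, which is the outgoing carry. A whole scan takes $O(\sqrt N\log N)$ time and records $O(\sqrt N)$ carries.

To \emph{refresh} a group, consider its first nonblank cell, with old value $x$. After carries $c_1,\ldots,c_s$ pass through, this cell holds $\min\{x,c_1,\ldots,c_s\}$, and the other $s$ values have moved on as carries. Neither that minimum nor the outgoing multiset depends on the order of the carries. The same argument then applies to the next nonblank cell. We therefore put the recorded carries in a min-heap and visit the nonblank cells in order. At each one, insert its old value and extract the minimum into the cell. Finally, discard the record. This takes $O((\sqrt N+s)\log N)$ time.

To access a cell, refresh its group, perform the access, and rebuild the max-heap. To find a maximum, compare the tops of all heaps and refresh the winning group. Each recorded carry takes part in at most one refresh, so the stated bound follows.
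\end{proof}

\subsection{Merging a region}
\label{sec:merge}

The update rules glue only the two ends of the order. Planarity lets us bring every edge of a region into that position during a single trip around it.

We say that a vertex $v$ \emph{carries} a positroid if we hold the profile of a positroid on $\delta(v)$, ordered clockwise from some starting half.

\begin{definition}[Regions and tours]
\label{def:tour}
A \emph{region} of a connected plane graph $H$ is a connected vertex set $Z$ whose complement is connected or empty. Fix a spanning tree of $H[Z]$. Start at a half at $Z$, choosing one whose edge leaves $Z$ if possible, and root the tree at its vertex. The \emph{tour} lists the halves of a vertex clockwise from its starting half. Immediately after listing a half of a tree edge to a child, it recursively tours the child, starting at the other half of that edge.
\end{definition}

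\begin{algorithm}[ht]
\caption{Merging a region}
\label{alg:merge}
\begin{algorithmic}[1]
\Procedure{Merge}{$Z$} \Comment{Lemma~\ref{lem:merge}}
\State Number the halves at $Z$ by $1,\ldots,L$ in the order of the tour.
\State Renumber the profiles at $Z$ and load their union into two tables of $2L$ cells.
\For{$i=1,\ldots,L$}
  \If{$i$ is the later half of an edge of $H[Z]$}
    \State Glue the first and last elements. \Comment{Lemma~\ref{lem:update}-(b)--(c)}
  \Else
    \State Rotate, renaming $i$ as $i+L$. \Comment{Lemma~\ref{lem:update}-(a)}
  \EndIf
  \State Log the type of the step and the changes to the greedy base.
\EndFor
\State \Return the final profile.
\EndProcedure
\end{algorithmic}
\end{algorithm}

The merge never looks inside the vertices that it combines. Its cost depends only on the number of halves that they present.

\begin{lemma}[Merge and undo]
\label{lem:merge}
Let $Z$ be a region whose vertices carry positroids on $L\ge1$ halves in total.
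\begin{itemize}
\item[(a)] Algorithm~\ref{alg:merge} glues every edge of $H[Z]$ in the direct sum of these positroids. Its output is a positroid carried by the vertex obtained by contracting $Z$.
\item[(b)] It takes $O(L^{3/2}\log(2L))$ time.
\item[(c)] Given a base of the output, we can undo all the gluings in reverse order, choosing an admissible base at each one, in $O(L\log(2L))$ time.
\end{itemize}
\end{lemma}
\begin{proof}
{\bf Proof of Part (a).}
The tour is built by repeatedly inserting the halves of a child consecutively. The direct sum is thus a positroid by Lemma~\ref{lem:closure}-(a), and Lemma~\ref{lem:profile}-(d) gives its profile.

The halves of a tree edge are adjacent in the tour. The other halves appear in the clockwise order at the vertex obtained by contracting the tree. At that vertex, the non-tree edges of $H[Z]$ are self-loops of a plane graph, so no two of them interleave. Since $H-Z$ is connected or empty, all edges leaving $Z$ lie on the same side of each self-loop. If there are such edges, the tour starts with one of them. Hence none appears between the two halves of an edge of $H[Z]$.

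It follows that the halves between the two halves of an edge are paired among themselves. At step $i$, the first element is $i$. If $i$ is a later half, then everything between its partner and $i$ has been glued, so its partner is the last element. Each step is therefore valid, and Lemma~\ref{lem:closure} keeps the matroid a positroid. At the end, every remaining half has been rotated once. These halves are again in tour order, which is the order at the contracted vertex.

{\bf Proof of Part (b).}
The current elements have increasing names in $[2L]$. The rules use only their relative order, so gaps between names do no harm. During a gluing we represent $k+1$ by $2L+1$.

By Lemma~\ref{lem:profile}-(c), the table in Lemma~\ref{lem:update}-(c) is obtained from that of $A(M)$ as follows. Erase the cells of the first and last elements, and add $(y,k+1)$ if $(1,y)\in A(M^*)$ with $1<y<k$. For the carry, $f(1)=j$ if $(1,j)\in A(M)$, and otherwise $f(1)=k+1$. Likewise $f(0)=x$ if $(x,k)\in A(M^*)$, and otherwise $f(0)=0$.

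A link with a given left end is found by one read. A link with right end $k$ is found by a maximum query, as are the at most two values erased after the scan. Every step thus uses $O(1)$ table operations, and Lemma~\ref{lem:table} gives the bound.

The right ends in $A(M)$ change only through writes, erasures, and the initial and final carry. By Lemma~\ref{lem:profile}-(a), each step therefore changes the greedy base in $O(1)$ known elements. The log takes $O(L)$ time and space.

{\bf Proof of Part (c).}
Read the log backwards, maintaining the greedy base $I$ and the chosen base $B$. Store the numbers $\one[j\in I]-\one[j\in B]$, for $j\in[2L]$, at the leaves of a balanced binary tree. Each node keeps the sum and the minimum prefix sum of its leaves. A change takes $O(\log(2L))$ time.

Undoing a rotation renames one element. Undoing a degenerate gluing adds both elements to $B$ if they are coloops, and neither if they are loops. For any other gluing, restore $I$ and add the first element to $B$. If some prefix sum is negative, replace it by the last element. Since $|I\cap[1,q]|=\rho[1,q]$, this is the test of Lemma~\ref{lem:tests}-(b).
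\end{proof}

\subsection{Bootstrapping across scales}
\label{sec:bootstrap}

One merge of the whole graph would take $\widetilde O(n^{3/2})$ time. We instead glue most edges in small merges, so that large merges see few edges. From now on, $G$ is a selection instance with $n$ vertices and bounded degree.

\begin{definition}[Scales and classes]
Fix a separator tree of the simple graph underlying $G$, and let $N_j:=(3/2)^j$. The partition $\cP_j$ consists of the maximal sets of the tree that have at most $N_j$ vertices, together with a singleton for each remaining vertex. The \emph{class} of an edge is the least $j$ such that its endpoints lie in one part of $\cP_j$.
\end{definition}

Each partition refines the next, and $\cP_0$ consists of singletons. Edges of high class are rare both locally and globally.

\begin{lemma}[Counting edges by class]
\label{lem:classes}
All classes can be computed in $O(n)$ time, and the following hold.
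\begin{itemize}
\item[(a)] Each part of $\cP_j$ contains $O(\sqrt{N_j})$ edges of class $j$.
\item[(b)] There are $O(n/\sqrt{N_j})$ edges of class at least $j$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $X$ be the smallest set of the tree that contains both endpoints of an edge. One endpoint lies in the separator of $X$, and the other lies in the separator of $X$ or of a descendant. So $X$ is found by comparing two sizes. The class is the $j$ with $N_{j-1}<|X|\le N_j$.

{\bf Proof of Part (a).}
A parent of $X$ has at least $3|X|/2>N_j$ vertices, so $X$ itself is the part of $\cP_j$ that contains the edge. Its separator meets $O(\sqrt{N_j})$ edges, because the degree is bounded.

{\bf Proof of Part (b).}
At most $n/N_{j-1}$ parts of $\cP_j$ contain an edge of class $j$. Apply Part (a) and sum the geometric series over the classes.
\end{proof}

A connected piece of a part need not be a region, since it may surround other vertices. We finish everything that it surrounds first. The block tree supplies this order.

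\begin{definition}[Level-$i$ instances]
\label{def:instance}
A \emph{level-$i$ instance} $(H,o)$ is a plane graph $H$, obtained from $G$ by contracting connected sets, and a vertex $o$ of $H$, such that the following hold.
\begin{enumerate}
\item The graph $H-o$ is nonempty and connected, and its vertices carry positroids.
\item Every edge of $H-o$ has class at least $i$. For each $v\ne o$, the halves in $\delta(v)$ come from vertices of a single part of $\cP_{i-1}$.
\item For each $j$, the edges of class $j$ at $o$ lie in a single part of $\cP_j$.
\end{enumerate}
A \emph{cluster} is a connected component of the graph on $V(H)-o$ formed by the edges of class $i$.
\end{definition}

Let $H'$ be obtained by contracting every cluster. Since $H'-o$ is connected, $o$ lies in exactly one block, which we take as the root of the block tree. The \emph{top} $o_K$ of a block $K$ is its parent cut vertex, or $o$ for the root block. Each cluster $Z$ is a non-top vertex of exactly one block, and it is the top of its child blocks. The \emph{territory} of $K$ is the set of vertices of $H$ in the component of $H'-o_K$ that contains $K-o_K$. A territory and its complement are both connected.

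\begin{algorithm}[ht]
\caption{The bootstrapped solver}
\label{alg:collapse}
\begin{algorithmic}[1]
\Procedure{Collapse}{$H,o,i$} \Comment{Lemmas~\ref{lem:correct} and~\ref{lem:time}}
\If{$H$ has two vertices}
  \State \Return the profile carried by the vertex other than $o$.
\EndIf
\State Compute the clusters, the graph $H'$, and its rooted block tree.
\For{each block $K$, descendants first}
  \For{each cluster $Z$ in $K-o_K$}
    \State Let $Z^+$ consist of $Z$ and the contracted territories of its child blocks.
    \State Let the vertex $Z$ of $K$ carry \Call{Merge}{$Z^+$}.
  \EndFor
  \State Let the contracted territory of $K$ carry \Call{Collapse}{$K,o_K,i+1$}.
\EndFor
\State \Return the profile for the territory of the root block.
\EndProcedure
\end{algorithmic}
\end{algorithm}

We must check that every merge receives a region and every recursive call receives an instance. The same check bounds the edges that one merge can see.

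\begin{lemma}[Correctness of the recursion]
\label{lem:correct}
Let $(H,o)$ be a level-$i$ instance.
\begin{itemize}
\item[(a)] For every cluster $Z$ and every $j$, the edges of class $j$ incident with $Z$ lie in a single part of $\cP_j$.
\item[(b)] Algorithm~\ref{alg:collapse} glues each edge of $H-o$ exactly once and returns the positroid carried by the contraction of $H-o$. Each of its direct recursive calls receives a level-$(i+1)$ instance.
\end{itemize}
\end{lemma}
\begin{proof}
{\bf Proof of Part (a).}
An edge of class $i$ lies in one part of $\cP_i$. By Condition 2, all halves at $Z$ therefore come from one part $X$ of $\cP_i$. For $j\ge i$, the edges in question lie in the part of $\cP_j$ that contains $X$. For $j<i$, they are incident with $o$, and Condition 3 applies.

{\bf Proof of Part (b).}
We use downward induction on $i$. If $i$ exceeds every class, then $H-o$ has no edge, so $H$ has two vertices. In that case there is nothing to glue.

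Otherwise, we show for each block $K$ in turn that its iteration completes the gluing of its territory. Let $Z$ be a cluster in $K-o_K$. The components of $H-Z$ are the territories of the child blocks of $Z$ and one component containing $o$. Those territories are already glued. After contracting them, $Z^+$ is a region, and Lemma~\ref{lem:merge}-(a) applies. The halves that remain are the halves of $Z$ in $K$.

Thus $K$ is the plane graph obtained from $H$ by contracting each of these sets $Z^+$, and by contracting the complement of the territory of $K$ to $o_K$. Condition 1 holds because $K$ is a block. An edge of $K-o_K$ is an edge of $H-o$ between different clusters, so its class exceeds $i$. The rest of Condition 2 was shown in the proof of Part (a). Condition 3 is inherited if $o_K=o$, and otherwise it is Part (a).

By induction, the recursive call glues the edges of $K-o_K$, which are the last unglued edges of the territory. The territory of the root block is $V(H)-o$.
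\end{proof}

An edge at $o$ can stay in the recursion long after the level of its class. Few edges do so, because few calls at high levels have any work left.

\begin{lemma}[Total cost]
\label{lem:time}
If $(G,o)$ is a level-$1$ instance, then \textnormal{\textsc{Collapse}}$(G,o,1)$ takes $O(n)$ time. So does undoing all of its merges.
\end{lemma}
\begin{proof}
Call an invocation \emph{proper} if its graph has more than two vertices. Apart from its merges and its proper subcalls, a proper call takes time linear in its number of edges.

\paragraph{Step 1: Count Appearances of Edges.}
Calls at the same level have disjoint edge sets. A proper level-$i$ call contains an edge of class at least $i$. By Lemma~\ref{lem:classes}-(b), there are $O(n/\sqrt{N_i})$ such calls. For $j<i$, the edges of class $j$ in one of them are incident with its distinguished vertex. There are $O(\sqrt{N_j})$ of these, by Condition 3 and Lemma~\ref{lem:classes}-(a).

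Let $a_j$ be the total number of appearances of edges of class $j$ in proper calls. We have
\begin{equation}
a_j=O\Big(2j\cdot\frac{n}{\sqrt{N_j}}+\sum_{i>2j}\frac{n}{\sqrt{N_i}}\sqrt{N_j}\Big)=O\Big(\frac{jn}{\sqrt{N_j}}\Big).
\label{eq:appearances}
\end{equation}
The first step counts each edge once per level up to level $2j$, and uses the preceding bounds above that level. The second step follows from the geometric series and $\sqrt{N_{2j}}=N_j$.

\paragraph{Step 2: Charge One Merge.}
Every half in the merge for a cluster $Z$ belongs to an edge incident with $Z$. Let $L_j$ count these edges in class $j$, so that the merge has $L\le2\sum_jL_j$ halves. Lemmas~\ref{lem:correct}-(a) and~\ref{lem:classes}-(a) give $L_j=O(\sqrt{N_j})$.

Choose $j$ to maximize $L_jN_j^{1/16}$. Since $\sum_sN_s^{-1/16}$ converges, $L=O(L_jN_j^{1/16})$. We have
\[
L^{3/2}\log(2L)=O(L^{8/5})=O(L_j\cdot L_j^{3/5}N_j^{1/10})=O(L_jN_j^{2/5}).
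\]
The first step absorbs the logarithm. The second step uses the bound on $L$, and the last step uses $L_j=O(\sqrt{N_j})$. By Lemma~\ref{lem:merge}-(b)--(c), charging $O(N_j^{2/5})$ to each of these $L_j$ edges pays for the merge and for undoing it.

\paragraph{Step 3: Add the Charges.}
Within one call, an edge is incident with at most two clusters. By Eq.~\eqref{eq:appearances}, the total time is
\[
O\Big(\sum_{j\ge1}a_jN_j^{2/5}\Big)=O\Big(n\sum_{j\ge1}j\,(2/3)^{j/10}\Big)=O(n).\qedhere
\]
\end{proof}

It remains to start the recursion and to read off the answer. The forward pass computes only profiles, and the backward pass chooses the halves.

\begin{theorem}[Formal version of Theorem~\ref{thm:informal}]
\label{thm:formal}
Fix a constant $\Delta$. Each of the following can be computed deterministically in $O(n)$ time and space, where $n$ is the number of vertices.
\begin{itemize}
\item[(a)] An optimal selection in a plane graph of degree at most $\Delta$.
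\item[(b)] A maximum matching in a simple bipartite planar graph of arbitrary degree.
\item[(c)] A maximum feasible flow, with any number of sources and sinks, in a planar digraph with $O(n)$ arcs whose integer capacities sum to at most $\Delta$ at each vertex.
\end{itemize}
\end{theorem}
\begin{proof}
{\bf Proof of Part (a).}
Compute the classes by Lemma~\ref{lem:classes}. Let each vertex $v$ carry the uniform matroid of rank $\alpha(v)$, and let $o$ be a leaf of a spanning tree of $G$. Then $(G,o)$ is a level-$1$ instance. Run \textsc{Collapse}$(G,o,1)$, and then merge its output with $o$. This last merge has at most $2\Delta$ halves.

By Lemmas~\ref{lem:correct}-(b) and~\ref{lem:merge}-(a), every edge is glued exactly once. By Lemma~\ref{lem:glue}-(c), the direct sum of the current positroids is at all times the matroid obtained from $M_0$ by the gluings so far. At the end it is the empty matroid.

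Starting from the empty base, undo the merges in reverse order by Lemma~\ref{lem:merge}-(c). Each undo turns a base of the output into a base of each input. Lemma~\ref{lem:greedy} shows that the resulting base of $M_0$ is an optimal selection. Lemma~\ref{lem:time} bounds the time, which also bounds the space.

{\bf Proof of Parts (b) and (c).}
Combine Part (a) with Lemma~\ref{lem:reduction}.
\end{proof}

\appendix
\section*{AI Disclosure}

The results and the text of this paper were produced by an AI model. The proofs have not been checked by a human referee or a proof assistant, and the algorithm has not been implemented.

\end{document}
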